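\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem*{notation*}{Notation}
\newtheorem*{convention*}{Convention}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}_2(\C)}
\newcommand{\Sk}{\mathcal{K}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{The colored Jones function classifies two--bridge knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two--bridge knots with the same colored Jones polynomials are isotopic. Among two--bridge knots of a given determinant $p$, it is enough to know their values at the single root of unity $-e^{i\pi/4N}$, for any sufficiently large $N$ prime to $p$.
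\end{abstract}

\maketitle

\section{Introduction}

Two--bridge knots are the knots obtained by closing a rational tangle. Each one is described by a fraction $q/p$ with $p$ odd, and by a theorem of Schubert~\cite{Sch56} its isotopy class corresponds exactly to the integer $p$ together with the pair $\{q,q^{-1}\}$ modulo $p$. Two features make them a natural test for quantum invariants: these invariants can be computed from a continued fraction, and a two--bridge knot has no mutant other than itself.

The Jones polynomial recovers $p$ but not $q$. Kanenobu~\cite{Kan86} constructed arbitrarily large families of two--bridge knots sharing one Jones polynomial. Such coincidences are tabulated and studied in~\cite{KS93,LR21}, and the search for the missing parameter is discussed in~\cite[Section~11]{DH26}. The colored Jones function $n\mapsto J_K(n)$ contains the same information as the Jones polynomials of all satellites of $K$. It does not see mutation~\cite{MT88}, and Przytycki asked whether mutation is its only ambiguity on prime simple knots~\cite[Problem~1.91]{Kir97}. In general it is not~\cite{ST09,DGST10}. For two--bridge knots there are closed formulas for $J_K(n)$ (see~\cite{Yua17} and the references there), and L\^e~\cite{Le06} computed the skein module of the exterior and proved the AJ conjecture in many cases. To our knowledge, it has remained open whether $J_K$ separates these knots.

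In this paper we prove that it does: \emph{the colored Jones function is a complete invariant of two--bridge knots, chirality included} (Theorem~\ref{thm:main}). In particular, the finite type invariants coming from $\mathfrak{sl}_2$ separate two--bridge knots.

We evaluate $J_K(n)$ at a root of unity, for colors $n$ close to half of the level. There it is governed by the binary dihedral representations of the knot group. Each of them contributes an amplitude given by a Reidemeister torsion, a phase given by a linking form, and a frequency in $n$ given by the logarithmic derivative of the longitude with respect to the meridian, which we call its slope. Asymptotics of this kind were conjectured for all knots by Charles and March\'e~\cite{CM15}, and proved for the figure eight knot and for torus knots~\cite{CM15,Cha11}. We establish the weak form that we need for every two--bridge knot (Theorem~\ref{thm:asym}). It combines L\^e's theorem with a semiclassical study of curve operators on the four--holed sphere, in the spirit of March\'e and Paul~\cite{MP15}.

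The remaining difficulty is that several representations may share a phase and a slope, so that their contributions may cancel. We square the resulting sums and reduce them modulo a prime above $2$. This removes all signs and cross terms and leaves two Gauss sums, which turn out to be the sum and the product of two roots of unity with exponents $q$ and $q^{-1}$. The slopes are essentially the Fourier transform of Burde's dihedral linking numbers, which are known to classify two--bridge knots~\cite{Bur75}. Reduction modulo $2$ has been used for these knots since Riley~\cite{Ril72}.

\section*{Organization}

Section~\ref{sec:knots} fixes our description of two--bridge knots. In Section~\ref{sec:reps} we compute the slopes of the dihedral representations and reduce them modulo $2$. Section~\ref{sec:skein} collects the skein theory that we use. The two theorems are stated and proved in Section~\ref{sec:results}, which ends with examples.

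\section{Two--bridge knots}\label{sec:knots}

We draw tangles in a square, with endpoints at the corners. The tangle $\infty$ consists of two vertical arcs. Let $R$ be the quarter turn of the square and let $T$ be the half twist of the two endpoints on the right. The handedness of $T$ is fixed by Eq.~\eqref{eq:T} below; the other choice would replace every knot by its mirror image. Words in $R$ and $T^{\pm1}$ applied to $\infty$ give the rational tangles. By Conway's theorem~\cite{Con70}, such a tangle is determined up to isotopy by its fraction, computed with the rules $R(f)=-1/f$ and $T(f)=f+1$.

\begin{notation*}
For $p>0$ odd and $q$ prime to $p$, the knot $K(q/p)$ is the union of the tangle $q/p$ and of a tangle $\infty$ in the complementary ball. Its determinant is $p$.
\end{notation*}

\begin{fact}[\cite{Sch56}]\label{fact:schubert}
The knots $K(q/p)$ and $K(q'/p')$ are isotopic if and only if $p=p'$ and $q'\equiv q^{\pm1} \pmod p$.
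\end{fact}

\begin{convention*}
In the sequel $K=K(q/p)$ with $p=2d+1\geqslant 3$ and $q$ odd, which is no restriction for a nontrivial knot. We write $q^*$ for an inverse of $q$ modulo $p$, and $\zeta=e^{2\pi i/p}$. The exterior $X$ of $K$ is cut by a four--holed sphere $\Sigma$ into the exterior $X_1$ of the tangle $q/p$ and the exterior $X_2$ of the tangle $\infty$. The curve $c\subset\Sigma$ separates the left corners from the right ones, and $c'\subset \Sigma$ separates the upper corners from the lower ones.
\end{convention*}

\begin{fact}[see \cite{Ril72,HS04}]\label{fact:group}
Put $\epsilon_k=(-1)^{\lfloor kq/p\rfloor}$ for $0<k<p$, so that $\epsilon_{p-k}=\epsilon_k$. Meridians $a,b$ of the two arcs of the tangle $\infty$ give a presentation
\[
\pi_1(X)=\langle a,b \mid wa=bw\rangle,\qquad w=a^{\epsilon_1}b^{\epsilon_2}\cdots a^{\epsilon_{p-2}}b^{\epsilon_{p-1}}.
\]
The preferred longitude commuting with $a$ is $\lambda=\overleftarrow{w}\,w\,a^{-2\sum\epsilon_k}$, where $\overleftarrow{w}$ is $w$ read backwards.
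\end{fact}

Since $p$ and $q$ are odd, $K$ crosses $\Sigma$ in the same direction at the two upper corners. Hence $c'$ is freely homotopic to $(ab)^{\pm1}$.

We will need continued fractions that avoid a given divisor of $p$.

\begin{lemma}\label{lem:farey}
Let $e>1$ divide $p$. There are integers $\alpha_1,\dots,\alpha_m$, with $m\geqslant1$, such that the tangle $q/p$ is $RT^{\alpha_1}RT^{\alpha_2}\cdots RT^{\alpha_m}R(\infty)$, and such that the vectors defined by
\[
(q_0,p_0)=(1,0),\quad (q_1,p_1)=(0,1),\quad (q_{r+1},p_{r+1})=\alpha_r(q_r,p_r)-(q_{r-1},p_{r-1})
\]
have the following properties:
\begin{enumerate}
\item $e$ does not divide $p_r$ for $1\leqslant r\leqslant m$;
\item $(q_{m+1},p_{m+1})=\varepsilon(q,p)$ and $\varepsilon p_m\equiv -q^*\pmod p$ for a sign $\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a walk in the Farey graph that begins with $\infty,0$ and ends at $q/p$. Call a vertex bad if $e$ divides its denominator. Two bad vertices are never adjacent, and the neighbors of any vertex span a connected subgraph. So we can replace each bad interior vertex by a detour through its neighbors. Write the vertices of the new walk as $q_r/p_r$, with signs chosen so that $q_rp_{r+1}-p_rq_{r+1}=1$. This defines the $\alpha_r$. The matrix with columns $(q_r,p_r)$ and $(q_{r+1},p_{r+1})$ is then $RT^{\alpha_1}\cdots RT^{\alpha_r}$, and all the assertions follow.
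\end{proof}

\section{On the dihedral representations and their slopes}\label{sec:reps}

\subsection{Deformations of the dihedral representations}

\begin{notation*}
For $0\leqslant j\leqslant d$ we put
\[
y_j=-2\cos\frac{2\pi j}{p},\qquad
s_j=2\sum_{k=1}^{p-1}\epsilon_k(\zeta^{jk}-1),\qquad
\tau_j=4\left|\sin\frac{2\pi j}{p}\,\sin\frac{2\pi q^*j}{p}\right| .
\]
\end{notation*}

The $y_j$ are distinct. The $s_j$ are real because $\epsilon_{p-k}=\epsilon_k$, and $s_0=0$. For $j\neq0$, the number $\tau_j$ is the modulus of the Reidemeister torsion $(t-1)(t^{q^*}-1)$ of the lens space $L(p,q)$ at $t=\zeta^{2j}$.

Consider the matrices $Z_\gamma=\left(\begin{smallmatrix}0&-e^{i\gamma}\\ e^{-i\gamma}&0\end{smallmatrix}\right)$. They satisfy $Z_\gamma^2=-1$ and $Z_\gamma Z_{\gamma'}Z_\gamma^{-1}=Z_{2\gamma-\gamma'}$. The existence part of the next lemma is well known (compare~\cite{HK97}).

\begin{lemma}\label{lem:slope}
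For $0\leqslant j\leqslant d$ and $\delta$ small there are representations $\rho_{j,\delta}\colon\pi_1(X)\to\SL$, analytic in $\delta$, with $\tr\rho_{j,0}(ab)=y_j$ and the following property. On a common eigenline, $\rho_{j,\delta}(a)$ and $\rho_{j,\delta}(\lambda)$ have eigenvalues $ie^{i\delta}$ and $1+is_j\delta+O(\delta^2)$.
\end{lemma}

\begin{proof}
We look for representations of the form
\[
a\mapsto Z_0e^{\delta Z_0},\qquad b\mapsto Z_\gamma e^{\delta Z_\gamma}.
\]
For $j=0$ take $\gamma=0$, which gives abelian representations. At $\delta=0$ the relation $wa=bw$ reads $Z_{-2d\gamma}=Z_\gamma$, so it holds for $\gamma=2\pi j/p$, and then $ab$ has trace $y_j$.

By Riley~\cite{Ril84}, an irreducible pair of matrices with eigenvalues $M^{\pm1}$ satisfies the relation if and only if $\tr(ab^{-1})$ is a root of a certain monic polynomial of degree $d$ with coefficients in $\Z[M^{\pm1}]$. At $M=i$ we have just found $d$ distinct roots, so they are simple and continue analytically. Since $\tr(ab^{-1})=2\sin^2\delta+2\cos^2\delta\cos\gamma$ and $\sin(2\pi j/p)\ne0$ for $j\neq0$, this gives an analytic function $\gamma=\gamma_j(\delta)$.

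At $\delta=0$ the word $\lambda$ is sent to the identity for \emph{every} $\gamma$, because $\sum\epsilon_k$ is even. We may therefore differentiate with $\gamma$ fixed. Each letter contributes its exponent times $Z_0$ or $Z_\gamma$, conjugated by the preceding letters. For the $k$-th letter of $\overleftarrow{w}$ this is $\epsilon_kZ_{k\gamma}$, and for the $k$-th letter of $w$ it is $\epsilon_kZ_{(p-k)\gamma}$. Using $\epsilon_{p-k}=\epsilon_k$ and $Z_t+Z_{-t}=2\cos t\,Z_0$, we get
\[
\frac{d}{d\delta}\Big|_{\delta=0}\rho_{j,\delta}(\lambda)=2\sum_k\epsilon_k(Z_{k\gamma}-Z_0)=s_jZ_0 .
\]
The required line is the $i$-eigenline of $Z_0$.
\end{proof}

\subsection{Reduction modulo $2$}

Fix a prime ideal $\fP$ containing $2$ in the ring of all algebraic integers. The $p$-th roots of unity remain distinct modulo $\fP$, while all eighth roots of unity become $1$. Put
\[
\chi_k=\zeta^k+\zeta^{-k},\qquad \Gamma(s)=\frac{s^2-4p^2}{16}.
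\]

\begin{lemma}\label{lem:mod2}
For $1\leqslant j\leqslant d$, the slope $s_j$ is nonzero and $\Gamma(s_j)$ is an algebraic integer. Modulo $\fP$,
\[
\tau_j\equiv\chi_j\,\chi_{q^*j},\qquad \tau_j\,\Gamma(s_j)\equiv\chi_j+\chi_{q^*j}.
\]
\end{lemma}

\begin{proof}
Let $z=\zeta^j$ and $z'=z^{q^*}$. The first congruence holds because $\tau_j=\pm(z-z^{-1})(z'-z'^{-1})$.

We have $s_j=-2p-4t$, where $t=\sum_{\epsilon_k=-1}(z^k-1)$. Hence $s_j/2\equiv1$, so that $s_j\neq0$, and $\Gamma(s_j)=t(t+p)$. The number of $k$ with $\epsilon_k=-1$ is even. Moreover $\lfloor kq/p\rfloor$ has the parity of $k+\overline{kq}$, where $\overline{kq}\in(0,p)$ is the remainder of $kq$. Consequently
\[
t\equiv\sum_{0<k<p}(k+\overline{kq})z^k\equiv\sum_{\substack{0<k<p\\ k\text{ odd}}}(z^k+z'^k)\equiv\frac1{1+z}+\frac1{1+z'} .
\]
In characteristic $2$ one has $(1+z)^{-1}+(1+z)^{-2}=(z+z^{-1})^{-1}$. Thus $\Gamma(s_j)\equiv t^2+t\equiv\chi_j^{-1}+\chi_{q^*j}^{-1}$.
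\end{proof}

\section{Review on the colored Jones function and skein modules}\label{sec:skein}

\subsection{The skein module of the exterior}

Let $\Sk(\cdot)$ denote the Kauffman bracket skein module over $\C[A^{\pm1}]$, and let $[n]=(A^{2n}-A^{-2n})/(A^2-A^{-2})$. Give $K$ the zero framing, and define skeins $K_n$ in its tubular neighborhood by $K_0=0$, $K_1=\emptyset$ and $K_{n+1}=K\cdot K_n-K_{n-1}$. For $f\in\Sk(X)$ set
\[
F_f(n)=(-1)^{n-1}\langle K_n\cup f\rangle,\qquad J_K(n)=F_\emptyset(n).
\]
Thus $J_K(2)/[2]$ is the Jones polynomial, and its modulus at $A^4=-1$ is $p$.

At $A=-1$, a representation $\rho$ defines a linear form on $\Sk(X)$, which sends a link to the product of $-\tr\rho$ over its components~\cite{Bul97}. Let $\mu$ act on $\Sk(X)$ by adding a meridian.

\begin{fact}[{\cite[Section 5]{Le06}}]\label{fact:le}
The module $\Sk(X)$ is free of rank $d+1$ over $\C[A^{\pm1},\mu]$.
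\end{fact}

The manifold $X$ is obtained from $\Sigma\times[0,1]$ by attaching one $2$-handle on each side. The handle sliding lemma therefore gives the following.

\begin{fact}[see \cite{Prz99}]\label{fact:slide}
The map $\Sk(\Sigma)\to\Sk(X)$ is onto. Its kernel is the sum of the kernels of $\Sk(\Sigma)\to\Sk(X_1)$ and $\Sk(\Sigma)\to\Sk(X_2)$.
\end{fact}

\begin{notation*}
Put $f_k=(-c')^k$ and $\Phi(y)=\prod_{j=0}^d(y-y_j)$. We use the column vectors $\mathbf F(n)=(F_{f_k}(n))_{0\leqslant k\leqslant d}$ and $\mathbf y_j=(y_j^k)_{0\leqslant k\leqslant d}$.
\end{notation*}

\begin{lemma}\label{lem:fiber}
Let $\mathfrak m$ be the ideal $(A+1,\mu)$. Then $f_0,\dots,f_d$ is a basis of the localization of $\Sk(X)$ at $\mathfrak m$, and $\Phi(-c')\in\mathfrak m\,\Sk(X)$.
\end{lemma}

\begin{proof}
The representations $\rho_{0,0},\dots,\rho_{d,0}$ define a map $\Sk(X)/\mathfrak m\Sk(X)\to\C^{d+1}$. It sends $f_k$ to $(y_0^k,\dots,y_d^k)$, so it is onto. By Fact~\ref{fact:le} it is an isomorphism, and it kills $\Phi(-c')$. The first assertion follows from Nakayama's lemma.
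\end{proof}

As in~\cite{FGL02,Le06}, the action of the boundary torus gives a recurrence in the color. We need its behavior at a traceless meridian.

\begin{proposition}\label{prop:rec}
There is a matrix $U(A,M)$ of rational functions, regular at $(-1,i)$, such that $\mathbf F(n+1)=U(A,A^{2n})\mathbf F(n)$ whenever $(A,A^{2n})$ is close to $(-1,i)$. For some sign $\eta$, it satisfies
\[
U(-1,ie^{i\delta})=1+i\delta\Lambda+O(\delta^2),\qquad\text{where }\Lambda\mathbf y_j=\eta s_j\mathbf y_j\ \text{ for all } j.
\]
\end{proposition}

\begin{proof}
The full twist of the solid torus multiplies $K_n$ by $(-1)^{n-1}A^{n^2-1}$. Let $\nu$ be the image of the longitude under this twist. It is homotopic to $a\lambda^\eta$ for a sign $\eta$. With $M=A^{2n}$, pushing curves into the solid torus gives $F_{\mu f}(n)=-(M+M^{-1})F_f(n)$ and
\begin{align*}
F_{\lambda f}(n)&=-F_f(n+1)-F_f(n-1),\\
F_{\nu f}(n)&=AM\,F_f(n+1)+AM^{-1}F_f(n-1).
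\end{align*}
Therefore
\begin{equation}\label{eq:shift}
(M-M^{-1})F_f(n+1)=A^{-1}F_{\nu f}(n)+M^{-1}F_{\lambda f}(n).
\end{equation}
Expand $\nu f_k$ and $\lambda f_k$ in the basis of Lemma~\ref{lem:fiber} and substitute $\mu=-M-M^{-1}$. Then Eq.~\eqref{eq:shift} defines $U$.

Now evaluate the same expansions at $A=-1$ on $\rho=\rho_{j,\delta}$. Let $M=ie^{i\delta}$ and let $L$ be the corresponding eigenvalue of $\rho(\lambda^\eta)$. Since
\[
\tr\rho(\nu)-M^{-1}\tr\rho(\lambda)=(M-M^{-1})L,
\]
the vector $((\tr\rho(ab))^k)_k$ is an eigenvector of $U(-1,M)$ with eigenvalue $L=1+i\eta s_j\delta+O(\delta^2)$. At $\delta=0$ these vectors form the basis $(\mathbf y_j)$, so $U(-1,i)=1$. Differentiating the eigenvector equation gives the formula for $\Lambda$.
\end{proof}

\subsection{The four--holed sphere at the middle color}

From now on
\[
A=-e^{i\pi/4N},\qquad x_k=\frac{k+1/2}{N}\quad(0\leqslant k\leqslant N-1).
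\]
Estimates refer to $N\to\infty$ with $K$ fixed. The letter $\omega$ stands for an eighth root of unity, which may depend on $N$ and may change from line to line.

Let $V_N$ be the skein space of the ball in which each of the four corners carries the Jones--Wenzl idempotent on $N-1$ strands. The following facts are standard recoupling theory~\cite{KL94}.

A basis of $V_N$ is given by planar graphs $H_0,\dots,H_{N-1}$. In $H_k$, the left corners meet at one vertex, the right corners meet at another, and the two vertices are joined by an edge of color $2k$. So $H_0$ is the tangle $\infty$. Gluing two balls defines a symmetric bilinear form with $(H_k,H_l)=\delta_{kl}\Theta_k^2/[2k+1]$, where $\Theta_k$ is real and nonzero, and $\Theta_0=(-1)^{N-1}[N]$. We write operators as matrices in the orthonormal basis $e_k=\sqrt{[2k+1]}\,H_k/\Theta_k$, and we use the Hermitian norm for which this basis is orthonormal.

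\begin{enumerate}
\item The rotation $R$ is real and orthogonal, and $R^2=1$. Hence $S=(-1)^{N-1}R$ is a real symmetric involution. The fusion formula $RH_0=\sum_k[2k+1]H_k/\Theta_k$ gives
\begin{equation}\label{eq:S0}
S_{k0}=\sqrt{\sin\pi x_0\,\sin\pi x_k}.
\end{equation}
\item The twist $T$ is diagonal, with entries
\begin{equation}\label{eq:T}
(-1)^{N-1-k}A^{2k(k+1)-(N^2-1)}=\omega\,(1+O(N^{-1}))\,e^{i\pi N(x_k^2/2+x_k)},
\end{equation}
where the scalar in front does not depend on $k$. A change of framing multiplies a tangle by a power of $(-1)^{N-1}A^{N^2-1}=\omega(1+O(N^{-1}))$.
\item The algebra $\Sk(\Sigma)$ acts on $V_N$. Curves parallel to the boundary act by $-A^{2N}-A^{-2N}=0$. The skein $-c$ acts by $Y=\operatorname{diag}(2\cos\pi x_k)$, and $-c'$ acts by $Y'=SYS$.
\end{enumerate}

Every essential non--peripheral curve is the image of $c$ under a word in $R$ and $T^{\pm1}$, so it acts with norm at most $2$. Hence each fixed element of $\Sk(\Sigma)$ acts with norm $O(1)$. The algebra is commutative at $A=-1$, so each fixed commutator acts with norm $O(N^{-1})$.

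The next lemma is a special case of the formulas in~\cite{MP15}. We include a proof to fix the signs.

\begin{lemma}\label{lem:jacobi}
One has $Y'e_k=\beta_{k+1}e_{k+1}+\beta_ke_{k-1}$, where $\beta_0=\beta_N=0$ and
\[
\beta_k=\left(1-\frac{\sin^2(\pi/2N)}{\sin^2(\pi k/N)}\right)^{-1/2}\qquad(0<k<N).
\]
\end{lemma}

\begin{proof}
The matrix $Y'$ is symmetric. It is tridiagonal because $c'$ crosses a disk dual to the middle edge twice.

Resolving the two crossings gives $cc'=A^2c_++A^{-2}c_-$ up to terms containing boundary curves, where $c_\pm$ are the images of $c'$ under $T$ and $T^{-1}$ in some order. The operators $c_\pm$ have the same diagonal as $c'$. Hence $(\cos\pi x_k+\cos\pi x_0)Y'_{kk}=0$, so $Y'_{kk}=0$ for $k<N-1$. The last diagonal entry vanishes too, since $\tr Y'=\tr Y=0$.

Put $B_k=\beta_k\sqrt{\sin\pi x_{k-1}\sin\pi x_k}$, with $B_0=0$. By Eq.~\eqref{eq:S0}, the equation $Y'Se_0=2\cos(\pi x_0)Se_0$ reads $B_k+B_{k+1}=2\cos\pi x_0\sin\pi x_k$. Thus $B_k=\sin(\pi k/N)$, which is the stated formula.
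\end{proof}

\section{The colored Jones function for two--bridge knots}\label{sec:results}

\subsection{Statement of the results}

\begin{theorem}\label{thm:main}
Let $K$ and $K'$ be two--bridge knots.
\begin{enumerate}
\item If $J_K(n)=J_{K'}(n)$ for all $n\geqslant1$, then $K$ and $K'$ are isotopic.
\item Suppose that $K$ and $K'$ have the same determinant $p$ and are not isotopic. Then for every sufficiently large $N$ prime to $p$ there is a color $n$, with $N\leqslant n\leqslant N+\sqrt N$, such that $J_K(n)$ and $J_{K'}(n)$ take different values at $A=-e^{i\pi/4N}$.
\end{enumerate}
\end{theorem}

We deduce this from the following asymptotic formula.

\begin{theorem}\label{thm:asym}
Let $K=K(q/p)$. There are a sign $\eta$ and eighth roots of unity $\omega_j=\omega_j(N)$ such that, at $A=-e^{i\pi/4N}$ and uniformly for integers $0\leqslant\kappa\leqslant\sqrt N$,
\[
\frac{\pi\sqrt p}{\sqrt2\,N^{3/2}}\bigl(J_K(N+\kappa)-J_K(N)\bigr)
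=\sum_{j=1}^d\omega_j\,\zeta^{Nq^*j^2}\sqrt{\tau_j}\,\bigl(e^{i\pi\eta s_j\kappa^2/4N}-1\bigr)+o(1).
\]
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:asym}}

Frame the tangle $q/p$ so that its closure has framing zero. Its class in $V_N$ is $\Theta_0\psi$, where $\psi$ is a unit vector. For a smooth function $g$ on $\R$ put
\[
I_N(g)=(e_0,\,g(Y')\psi).
\]
Let $m_j=m_j(N)$ be the value of $I_N$ on the polynomial of degree $d$ which is $1$ at $y_j$ and $0$ at the other $y_{j'}$. Since $F_{f_k}(N)=(-1)^{N-1}[N]^2I_N(y^k)$, we have
\begin{equation}\label{eq:init}
\mathbf F(N)=(-1)^{N-1}[N]^2\sum_{j=0}^dm_j\,\mathbf y_j .
\end{equation}
We estimate the $m_j$, and then pass from the color $N$ to $N+\kappa$ with Proposition~\ref{prop:rec}.

\medskip\noindent\textit{Localization.}

\begin{claim}\label{claim:loc}
For each smooth $g$ one has $I_N(g)=\sum_jm_j\,g(y_j)+O(N^{-1})$. Moreover $m_0=o(1)$.
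\end{claim}

\begin{proof}
Subtracting an interpolation polynomial, we may assume that $g=g_1\Phi$ with $g_1$ smooth. As the spectrum of $Y'$ lies in $[-2,2]$, we may also assume that $g_1$ has compact support. By Lemma~\ref{lem:fiber} and Fact~\ref{fact:slide}, we can write in $\Sk(\Sigma)$
\[
\Phi(-c')=u_1+u_2+(A+1)u_3+\mu u_4,
\]
where $\mu$ is a boundary curve, $u_1$ vanishes in $\Sk(X_1)$ and $u_2$ vanishes in $\Sk(X_2)$. Then $u_1\psi=0$, and $(e_0,u_2v)=0$ for all $v\in V_N$. The third term has norm $O(N^{-1})$ and the fourth acts by zero. Hence
\[
I_N(g)=(e_0,[g_1(Y'),u_2]\psi)+O(N^{-1}).
\]
We have $\|[e^{itY'},u_2]\|\leqslant|t|\,\|[Y',u_2]\|$ and $\|[Y',u_2]\|=O(N^{-1})$. Integrating against the Fourier transform of $g_1$ gives $I_N(g)=O(N^{-1})$.

For the last assertion, take $0\leqslant g\leqslant1$ supported near $y_0=-2$, with $g(y_0)=1$. Then $|m_0|\leqslant\|g(Y')e_0\|+O(N^{-1})$. By Eq.~\eqref{eq:S0}, $\|g(Y')e_0\|^2$ converges to $\frac14\int_{-2}^2g^2$, which can be made arbitrarily small.
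\end{proof}

\noindent\textit{The matrix $S$ away from its edges.}

\begin{claim}\label{claim:kernel}
Let $I\subset(0,1)$ be a compact interval. For $x_k,x_l\in I$ one can write $S_{kl}=\sqrt{2/N}\,\operatorname{Re}\bigl(C_l(k)e^{i\pi Nx_kx_l}\bigr)$ where, uniformly,
\[
C_l(k)=e^{-i\pi/4}+O(N^{-1}),\qquad C_l(k+1)-C_l(k)=O(N^{-2}).
\]
\end{claim}

\begin{proof}
Put $\theta=\pi x_l$. By Lemma~\ref{lem:jacobi}, the sequence $z_k=S_{kl}/S_{0l}$ satisfies
\[
\beta_{k+1}z_{k+1}+\beta_kz_{k-1}=2\cos\theta\,z_k,\qquad z_0=1.
\]
The normalized Legendre polynomials $\ell_k=\sqrt{2k+1}\,P_k(\cos\theta)$ satisfy the same recurrence with $\beta_k$ replaced by $\beta_k^0=(1-1/4k^2)^{-1/2}$ for $k\geqslant1$. As long as $k/N$ stays away from $1$, we have $\beta_k=\beta_k^0+O(N^{-2})$.

In this range both recurrences have transfer matrices $\left(\begin{smallmatrix}2\cos\theta&-1\\1&0\end{smallmatrix}\right)+O(k^{-2})$. The main term preserves a norm that is equivalent to the standard one, uniformly for $x_l\in I$. So all products of consecutive transfer matrices are bounded, and $z_k=\ell_k+O(N^{-1})$. Laplace's formula~\cite[Theorem 8.21.2]{Sze75} states that
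\[
\ell_k=\frac{2}{\sqrt{\pi\sin\theta}}\cos\bigl((k+\tfrac12)\theta-\tfrac\pi4\bigr)+O(k^{-1}).
\]
With Eq.~\eqref{eq:S0}, we obtain $S_{kl}=\sqrt{2/N}\,\bigl(\cos(\pi Nx_kx_l-\frac\pi4)+O(N^{-1})\bigr)$ for $x_k$ in a neighborhood of $I$.

Define $C_l(k)$ by requiring that $S_{k'l}=\sqrt{2/N}\operatorname{Re}(C_l(k)e^{i(k'+1/2)\theta})$ for both $k'=k-1$ and $k'=k$. The first estimate follows at once. The second follows from the recurrence, since $\beta_k=1+O(N^{-2})$ for $x_k$ near $I$.
\end{proof}

\noindent\textit{Wave packets.}
Let $h\in C_c^\infty(0,1)$ and let $\phi$ be a real quadratic polynomial with $\phi''\neq0$. Poisson summation and the stationary phase formula give, uniformly for bounded $t$,
\begin{multline}\label{eq:stat}
\frac1N\sum_kh(x_k)\,e^{i\pi N(\phi(x_k)-tx_k)}\\
=e^{\pm i\pi/4}\sqrt{\frac2{N|\phi''|}}\,\sum_{n\in\Z}(-1)^nh(x)\,e^{i\pi N(\phi(x)-(2n+t)x)}+O(N^{-3/2}).
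\end{multline}
Here $\pm$ is the sign of $\phi''$, and in the $n$-th term $x$ is the solution of $\phi'(x)=2n+t$.

Let $W(h,\phi)\in V_N$ be the vector with coordinates $N^{-1/2}h(x_k)e^{i\pi N\phi(x_k)}$. A sequence of vectors $u$ is a \emph{wave packet} with amplitude $h$ and phase $\phi$ if $\|u-\omega W(h,\phi)\|=O(N^{-1})$. By Eq.~\eqref{eq:T}, applying $T^\alpha$ to a wave packet adds $\alpha(x^2/2+x)$ to its phase.

\begin{claim}\label{claim:packet}
Let $u$ be a wave packet with amplitude $h$ and phase $\phi$. Suppose that $\phi'(\supp h)\subset 2n+\sigma\cdot(0,1)$ for an integer $n$ and a sign $\sigma$. Define $x(y)$ by $\phi'(x(y))=2n+\sigma y$. Then $Su$ is a wave packet with amplitude and phase
\[
\tilde h(y)=|\phi''|^{-1/2}h(x(y)),\qquad\tilde\phi(y)=\phi(x(y))-(2n+\sigma y)\,x(y).
\]
In particular $\tilde\phi'(y)=-\sigma x(y)$ and $\tilde\phi''=-1/\phi''$.
\end{claim}

\begin{proof}
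As $S$ is unitary, we may assume that $u=W(h,\phi)$. Choose a compact interval $I\subset(0,1)$ whose interior contains $\supp h$ and $\supp\tilde h$.

Suppose first that $x_l\in I$. By Claim~\ref{claim:kernel},
\[
(Su)_l=\frac1{\sqrt2\,N}\sum_kh(x_k)\Bigl(C_l(k)\,e^{i\pi N(\phi(x_k)+x_kx_l)}+\overline{C_l(k)}\,e^{i\pi N(\phi(x_k)-x_kx_l)}\Bigr).
\]
The sequence $h(x_k)(C_l(k)-e^{-i\pi/4})$ has supremum and total variation $O(N^{-1})$. The partial sums of the two exponentials are $O(\sqrt N)$, by van der Corput's second derivative test. So, by Abel summation, replacing $C_l(k)$ with $e^{-i\pi/4}$ causes an error $O(N^{-3/2})$. We then apply Eq.~\eqref{eq:stat} with $t=\pm x_l$. Only $t=\sigma x_l$ and the given $n$ contribute, and we get
\[
(Su)_l=\omega\,W(\tilde h,\tilde\phi)_l+O(N^{-3/2})
\]
with $\omega$ independent of $l$. These errors have total norm $O(N^{-1})$.

It remains to bound the coordinates with $x_l\notin I$. Put $v=2\cos\pi\phi'$. For $f$ supported in $\supp h$, Lemma~\ref{lem:jacobi} gives
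\[
\|Y'W(f,\phi)-W(vf,\phi)\|=O(\|f\|_{C^1}/N).
\]
Applying this to $f=e^{itv}h$ and integrating in $t$, we find
\[
\|e^{itY'}u-W(e^{itv}h,\phi)\|=O((1+t^2)/N).
\]
By Fourier inversion, $G(Y')u=W(G(v)h,\phi)+O(N^{-1})$ for every $G\in C_c^\infty(\R)$. Take $G$ equal to $1$ on $v(\supp h)=2\cos(\pi\supp\tilde h)$ and supported in $2\cos(\pi I)$. Then $Su=G(Y)Su+O(N^{-1})$, and the coordinates of $G(Y)Su$ with $x_l\notin I$ vanish.
\end{proof}

\noindent\textit{The contribution of a dihedral representation.}

\begin{claim}\label{claim:weight}
For $1\leqslant j\leqslant d$,
\[
m_j=\omega\,\frac{\pi}{2\sqrt{2Np}}\,\zeta^{Nq^*j^2}\sqrt{\tau_j}+O(N^{-1}).
\]
\end{claim}

\begin{proof}
Apply Lemma~\ref{lem:farey} with $e$ equal to the order of $\zeta^j$. Up to a change of framing and a sign, $\psi$ is $ST^{\alpha_1}S\cdots T^{\alpha_m}Se_0$. Let $g$ be supported in a sufficiently small neighborhood of $y_j$, with $g(y_j)=1$. We have $g(Y')S=Sg(Y)$, and the matrices $S$, $T$, $Y$ are symmetric. So Claim~\ref{claim:loc} gives
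\[
m_j=\omega\,(Se_0,u_m)+O(N^{-1}),\qquad u_1=T^{\alpha_1}g(Y)Se_0,\quad u_{r+1}=T^{\alpha_{r+1}}Su_r .
\]
By Eq.~\eqref{eq:S0}, $u_1$ is a wave packet with amplitude and phase
\[
h_1(x)=\sqrt{\tfrac\pi2\sin\pi x}\;g(2\cos\pi x),\qquad\phi_1(x)=\alpha_1(x^2/2+x).
\]
The amplitude is supported near $\xi_1=1-2j/p$.

Put $v_r=q_r-2jp_r/p$, so that $v_{r+1}=\alpha_rv_r-v_{r-1}$. By Lemma~\ref{lem:farey}, $v_r\notin\Z$ for $1\leqslant r\leqslant m$, while $v_{m+1}=\varepsilon(q-2j)$ is an odd integer. We show by induction that $u_r$ is a wave packet whose amplitude $h_r$ is supported near a point $\xi_r\in(0,1)$, whose phase satisfies $\phi_r''=p_{r+1}/p_r\ne0$, and for which
\begin{equation}\label{eq:induct}
\xi_r+1\equiv\delta_rv_r,\qquad\phi_r'(\xi_r)+1\equiv\delta_rv_{r+1}\pmod{2\Z}
\end{equation}
with a sign $\delta_r$. This holds for $r=1$ with $\delta_1=1$. If it holds for some $r<m$, then $\phi_r'(\xi_r)$ is not an integer. Write it as $2n_r+\sigma_r\xi_{r+1}$ with $\xi_{r+1}\in(0,1)$. Claim~\ref{claim:packet} applies and gives
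\[
\phi_{r+1}''=\alpha_{r+1}-1/\phi_r'',\qquad\phi_{r+1}'(\xi_{r+1})=-\sigma_r\xi_r+\alpha_{r+1}(\xi_{r+1}+1).
\]
This proves the assertion for $r+1$, with $\delta_{r+1}=\sigma_r\delta_r$.

By Eq.~\eqref{eq:induct}, $\phi_m'(\xi_m)$ is an even integer $2n_m$. We evaluate $(Se_0,u_m)$ using Eq.~\eqref{eq:S0} and Eq.~\eqref{eq:stat} with $t=0$. Since $|\phi_1''\cdots\phi_m''|=p$, the result is
\[
m_j=\omega\,\frac\pi{\sqrt{2Np}}\sqrt{\sin\pi\xi_1\,\sin\pi\xi_m}\;e^{i\pi N\Psi(\xi)}+O(N^{-1}),
\]
where $\xi=(\xi_1,\dots,\xi_m)$ is the critical point of
\[
\Psi(t_1,\dots,t_m)=\sum_{r=1}^m\Bigl(\frac{\alpha_r}2t_r^2+(\alpha_r-2n_r)t_r\Bigr)-\sum_{r=1}^{m-1}\sigma_rt_rt_{r+1}.
\]
By Eq.~\eqref{eq:induct} and $p_m\equiv\pm q^*\pmod p$, we have $4\sin\pi\xi_1\sin\pi\xi_m=\tau_j$.

It remains to compute the phase. Let $Q$ be the tridiagonal matrix with diagonal entries $\alpha_r$ and adjacent entries $-1$, and let $\mathbf w=(\delta_r\xi_r)_r$. At a critical point, $\Psi$ equals minus its quadratic part, so $\Psi(\xi)=-\frac12\mathbf w^{\mathsf T}Q\mathbf w$. By Eq.~\eqref{eq:induct}, $\mathbf w$ is congruent modulo $\Z^m$ to $\mathbf w'=-\frac{2j}p(p_1,\dots,p_m)$. The vector $Q\mathbf w'=(0,\dots,0,-2j\varepsilon)$ is integral. Hence, modulo $\Z$,
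\[
\mathbf w^{\mathsf T}Q\mathbf w\equiv\mathbf w'^{\mathsf T}Q\mathbf w'=\frac{4j^2\varepsilon p_m}p\equiv-\frac{4q^*j^2}p .
\]
Thus $e^{i\pi N\Psi(\xi)}$ is $\zeta^{Nq^*j^2}$ times a fourth root of unity.
\end{proof}

\noindent\textit{Changing the color.}
For $0\leqslant k\leqslant\sqrt N$ we have $A^{2(N+k)}=ie^{i\delta}$ with $\delta=\pi k/2N$. Both $A+1$ and $\delta^2$ are $O(N^{-1})$, so Proposition~\ref{prop:rec} gives
\[
U(A,A^{2(N+k)})=\exp(i\pi k\Lambda/2N)+O(N^{-1}).
\]
The eigenvalues of $\Lambda$ are real, so these exponentials are isometries for the maximum norm in the basis $(\mathbf y_j)$. The product over $0\leqslant k<\kappa$ is therefore $\exp(i\pi\kappa^2\Lambda/4N)+O(N^{-1/2})$.

We apply this product to Eq.~\eqref{eq:init} and take the first coordinate. All the $m_j$ are $o(1)$ by Claims~\ref{claim:loc} and~\ref{claim:weight}, so
\[
J_K(N+\kappa)=(-1)^{N-1}[N]^2\Bigl(\sum_{j=0}^dm_j\,e^{i\pi\eta s_j\kappa^2/4N}+o(N^{-1/2})\Bigr).
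\]
Subtracting $J_K(N)$ removes the term $j=0$, because $s_0=0$. Theorem~\ref{thm:asym} now follows from Claim~\ref{claim:weight} and $[N]\sim2N/\pi$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

The polynomial $J_K(2)$ determines $p$, and $p=1$ only for the unknot. So it suffices to prove (2) with $p\geqslant3$. Let $K=K(q/p)$ and $K'=K(q'/p)$. Suppose that, for infinitely many $N$ prime to $p$, the values of $J_K(n)$ and $J_{K'}(n)$ agree for all $N\leqslant n\leqslant N+\sqrt N$. We must show that $K$ and $K'$ are isotopic.

Pass to a subsequence along which the class of $N$ modulo $p$ and all the $\omega_j$, for both knots, are constant. For real $s$ define the algebraic integer
\[
D_K(s)=\sum_{\substack{1\leqslant j\leqslant d\\ \eta s_j=s}}\omega_j\,\zeta^{Nq^*j^2}\sqrt{\tau_j},
\]
and define $D_{K'}(s)$ in the same way. Taking $\kappa=\lfloor u\sqrt N\rfloor$ in Theorem~\ref{thm:asym} and passing to the limit, we get
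\[
\sum_s\bigl(D_K(s)-D_{K'}(s)\bigr)\bigl(e^{i\pi su^2/4}-1\bigr)=0\qquad(0\leqslant u\leqslant1).
\]
Only nonzero values of $s$ occur, by Lemma~\ref{lem:mod2}. Distinct exponentials are linearly independent on an interval, so $D_K=D_{K'}$. In particular the two knots have the same sums
\[
\Sigma_0=\sum_sD_K(s)^2,\qquad\Sigma_1=\sum_s\Gamma(s)\,D_K(s)^2 .
\]

Modulo $\fP$, squaring is additive and $\omega_j\equiv1$. The function $\Gamma$ is even, so the sign $\eta$ plays no role. Lemma~\ref{lem:mod2} gives
\[
\Sigma_0\equiv\sum_{j=1}^d\zeta^{2Nq^*j^2}\bigl(\chi_{(1+q^*)j}+\chi_{(1-q^*)j}\bigr),\qquad
\Sigma_1\equiv\sum_{j=1}^d\zeta^{2Nq^*j^2}\bigl(\chi_j+\chi_{q^*j}\bigr).
\]
Let $\vartheta$ be the primitive $p$-th root of unity with $\vartheta^{-8N}=\zeta$. It is the same for both knots. For any integer $k$, completing the square gives
\[
\sum_{j=1}^d\zeta^{2Nq^*j^2}\chi_{kj}=\vartheta^{qk^2}\sum_{j\in\Z/p}\zeta^{2Nq^*j^2}-1\equiv\vartheta^{qk^2}+1,
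\]
because the terms $j$ and $-j$ of the Gauss sum cancel modulo $2$. Therefore
\begin{equation}\label{eq:final}
\Sigma_0\equiv(\vartheta^2+\vartheta^{-2})\,\vartheta^{q}\,\vartheta^{q^*},\qquad\Sigma_1\equiv\vartheta^{q}+\vartheta^{q^*}\pmod\fP .
\end{equation}
Since $\vartheta^4\neq1$, the factor $\vartheta^2+\vartheta^{-2}$ is nonzero modulo $\fP$. So the pairs $\{\vartheta^q,\vartheta^{q^*}\}$ and $\{\vartheta^{q'},\vartheta^{q'^*}\}$ have the same sum and the same product in the residue field, and hence coincide there. The $p$-th roots of unity are distinct modulo $\fP$, so $q'\equiv q^{\pm1}\pmod p$. By Fact~\ref{fact:schubert}, $K$ and $K'$ are isotopic. \qed

\subsection{Examples}

\begin{enumerate}
\item For the trefoil $K(1/3)$ we have $\tau_1=3$ and $s_1=-6$, which is the slope of the curve $LM^6+1=0$. Here $\Gamma(s_1)=0$, in agreement with Lemma~\ref{lem:mod2}.

\item For the figure eight knot $K(3/5)$ the signs $\epsilon_k$ are $+,-,-,+$. Thus $\tau_1=\tau_2=\sqrt5$ and $s_1=-s_2=2\sqrt5$. These are the slopes at $(M,L)=(i,1)$ of the two branches of its $A$-polynomial curve
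\[
L+L^{-1}=M^4-M^2-2-M^{-2}+M^{-4}.
\]

\item Up to mirror image, $K(13/49)$ and $K(27/49)$ are the knots $10_{22}$ and $10_{35}$, a well known pair with equal Jones polynomials. The pairs $\{q,q^*\}$ are $\{13,34\}$ and $\{27,20\}$. Both have sum $47$, so the first congruence in Eq.~\eqref{eq:final} does not separate the knots. The second one, which involves the slopes, does.
\end{enumerate}

\begin{remark}
The reduction modulo $2$ uses that $p$ is odd, so the proof does not cover two--bridge links with two components. We have also not tried to make the lower bound on $N$ in Theorem~\ref{thm:main} explicit.
\end{remark}

\end{document}
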